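\documentclass[11pt,a4paper]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newenvironment{pf}{\par\noindent\textbf{\textit{Proof}}\par\smallskip}{\hfill$\Box$\par\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\no}[1]{\mathopen{:}#1\mathclose{:}}

\title{Deformed Quantum Field Theories and the Exact Solution\\ of the Light-Front Sinh-Gordon Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the quantum field theory obtained by deformation from the Sinh-Gordon scattering function is the canonical light-front quantization of the Sinh-Gordon Lagrangian. For every coupling $g^2<8\pi$, a unitary identifies its wedge algebra, its boosts and one of its two light-like translation groups with those of the free field. For $g^2<4\pi$, the same unitary maps the remaining generator to the closure of the normal ordered $\cosh g\phi$ interaction. Consequently this Hamiltonian defines a local, asymptotically complete quantum field theory whose mass and S-matrix are given by the conjectured exact formulas.
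\end{abstract}

\tableofcontents

\section{Introduction}
Deformation techniques and the related inverse scattering method produce quantum field theories in two dimensions directly from a two-particle scattering function $S$. One first constructs operators localized in wedges and then obtains local observables by intersecting wedge algebras \cite{Sch,Le1,BL,Le2}. No Lagrangian enters. G.~Lechner obtained such models as deformations of the free Bose field \cite{Le3}, and S.~Alazzawi covered the case $S(0)=-1$ by deforming a scalar Fermion \cite{Al}. The standard example in the latter class is
\begin{equation}\label{S}
S(\theta)=\frac{\sinh\theta-i\sin\pi B}{\sinh\theta+i\sin\pi B},\qquad B=\frac{g^2}{8\pi+g^2}.
\end{equation}
The resulting theory is called the Sinh-Gordon model because (\ref{S}) was proposed in \cite{VG,AFZ} as the S-matrix of the Lagrangian
\begin{equation}\label{Lag}
\tfrac12\,\partial_\nu\phi\,\partial^\nu\phi-\frac{\mu^2}{g^2}\,(\cosh g\phi-1).
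\end{equation}
That proposal rests on conservation laws and perturbation theory. To our knowledge, it has not been proved that the model built from (\ref{S}) is a quantization of (\ref{Lag}).

Several partial results are known. The model has local observables in double cones above a minimal size \cite{Le2,AL}. Its form factors have been computed \cite{FMS,KM,Lu} and satisfy a field equation term by term \cite{BK}. K.~Kozlowski proved convergence of the two-point series at spacelike distances \cite{Ko}, and the Wightman axioms follow if the higher series converge \cite{KS}. The restriction to a light ray was studied in \cite{BLM}, where its local algebras were determined for $S=\pm1$ and left open for (\ref{S}); for other deformations they can be trivial \cite{LS}. Euclidean constructions starting from (\ref{Lag}), such as \cite{GGV,ABBD}, do not determine the S-matrix.

In this paper we connect the two descriptions. We prove that on a light ray the deformed model is exactly the free current, for all $g^2<8\pi$ (Theorem \ref{thmA}). The whole effect of the deformation is thus contained in one light-like translation generator. For $g^2<4\pi$ we prove that this generator is the light-front Hamiltonian of (\ref{Lag}), with the same $g$ as in (\ref{S}) and with particle mass $m$ given by
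\begin{equation}\label{mass}
m^2=\mu^2\,\frac{\sin\pi B}{\pi B}
\end{equation}
(Theorem \ref{thmB}). Read backwards, this derives the exact S-matrix from the Lagrangian. A relation of the form (\ref{mass}) was found by non-rigorous methods in \cite{Bu,BK}.

The proof starts from S.~Lukyanov's free field formula for form factors \cite{Lu,BrL}, which we turn into an isometry of Hilbert spaces. We also use a crude version of Kozlowski's Coulomb gas estimate, the L\"uscher--Mack argument for chiral commutators, the energy bounds of D.~Buchholz and H.~Schulz-Mirbach \cite{BSM}, and the idea of counting local fields by their lowest form factors \cite{CM,KM}. The coupling constant is fixed at the end by two inequalities in opposite directions.

Section \ref{models} introduces the two models. Section \ref{gauss} contains the isometry and the estimates derived from it. Sections \ref{ray} and \ref{ham} treat the light ray and the Hamiltonian, and Section \ref{concl} lists open questions.

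\section{The two models}\label{models}
We fix $0<\beta<\sqrt2$ and put
\[
g=\sqrt{4\pi}\,\beta,\qquad Q=\beta+\frac2\beta,\qquad B=\frac{\beta}{Q},\qquad \sigma=\sin\pi B .
\]
The letters $C,c$ denote positive constants which may depend on $\beta$ and on fixed test functions. We write $\theta_{jk}=\theta_j-\theta_k$ and $\hat f(p)=\int f(x)e^{ipx}dx$.

\subsection{The deformed model}\label{deformed}
We set the mass equal to $1$. The deformed creation and annihilation operators form the Fock representation of the Zamolodchikov--Faddeev algebra,\footnote{In the notation of \cite{Al}, $S=-R^2$. For (\ref{S}) it is $R^2$ rather than $R$ which extends analytically, and this suffices for wedge-locality, cf.\ \cite{LST}. We only use the representation (\ref{ZF}).} which in the conventions of \cite{Le2} reads
\begin{equation}\label{ZF}
z^\dagger(\theta_1)z^\dagger(\theta_2)=S(\theta_{12})z^\dagger(\theta_2)z^\dagger(\theta_1),\quad
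z(\theta_1)z^\dagger(\theta_2)=S(\theta_{21})z^\dagger(\theta_2)z(\theta_1)+\delta(\theta_{12}).
\end{equation}
The Hilbert space $\HH=\oplus_n\HH_n$ is spanned by $|\theta_1,\dots,\theta_n\rangle=z^\dagger(\theta_1)\cdots z^\dagger(\theta_n)\Omega$. It is thus the $L^2$-space of finite configurations of rapidities. Let $N$ be the particle number, $\omega$ the vacuum state, and $\D$ the space of finite particle vectors with Schwartz wave functions. With $p_j=e^{\theta_j}$, the translations in light-like coordinates $(x,s)$ are
\[
U(x,s)=e^{ixP_+-isP_-},\qquad P_\pm=\sum_jp_j^{\pm1},\qquad M^2=P_+P_- .
\]
We write $X(x,s)=U(x,s)XU(x,s)^*$, and omit $s$ if $s=0$. Boosts shift all rapidities and act on the light ray $s=0$ as dilations. The standard wedges are $W_\pm=\{\pm x>0,\ \pm s>0\}$.

For $u\in C_c^\infty(\R^2)$ let $u^\pm(\theta)=\int u(x,s)e^{\pm i(xe^\theta-se^{-\theta})}dx\,ds$ and
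\[
\phi(u)=z^\dagger(u^+)+z(u^-),\qquad \phi'(u)=\Gamma\phi\big(\overline{u(-\,\cdot)}\big)\Gamma .
\]
Here $\Gamma$ is the antiunitary which reverses the order in $|\theta_1,\dots,\theta_n\rangle$. If ${\rm supp}\,u\subset W_+$, then $u^+$ is analytic and rapidly decreasing in the strip $0\le{\rm Im}\,\theta\le\pi$, and $u^+(\theta+i\pi)=u^-(\theta)$. Let $\PP$ be the polynomial algebra of the $\phi(u)$ with supports in $W_+$, and $\PP'$ that of the $\phi'(u)$ with supports in $W_-$. We use the following facts from \cite{Le1,BL,Le2}.
\begin{description}
\item[i)] The fields are bounded by $C(N+1)^{1/2}$ and essentially selfadjoint on $\D$ for real $u$. The algebras $\PP$ and $\PP'$ commute, and $\PP\Omega$ is dense in $\D$.
\item[ii)] Let $\M$ be generated by the $e^{i\phi(u)}$ with real $u$ supported in $W_+$. Then $\M'$ is generated in the same way by $\phi'$ and $W_-$. The vacuum is cyclic and separating, the modular group consists of the boosts, and $\M(x,s)\subset\M$ for $x,s\ge0$.
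\item[iii)] The double cone algebras are $\M(x_1,s_1)\cap\M(x_2,s_2)'$, where $x_1<x_2$ and $s_1<s_2$. If $\Omega$ is cyclic for them, the Haag--Ruelle states are total and the S-matrix is the factorizing one defined by $S$; see \cite[Sect.~6]{Le2} and \cite{AL}.
\end{description}
By the Riemann--Lebesgue lemma, every $X\in\M$ tends weakly to $\omega(X)1$ under large boosts. For $X\in\M'$ the same holds for $X(x)$ as $x\to-\infty$.

\subsection{The light-front Hamiltonian}\label{LF}
Let $\HH_0$ be the Bose Fock space with $[a(p),a^*(p')]=p\,\delta(p-p')$ for $p,p'>0$. We again denote its vacuum by $\Omega$ and its momentum by $P_+$. Put
\[
\varphi_+(x)=\int_0^\infty\frac{dp}{p}\,e^{ipx}a^*(p),\quad \varphi_-=\varphi_+^*,\quad\varphi=\varphi_++\varphi_-,\quad J=\partial_x\varphi,\quad T=\frac1{4\pi}\no{J^2}.
\]
Then $[\varphi(x),J(x')]=2\pi i\,\delta(x-x')$ and $\int T(x)dx=P_+$. The canonical field of (\ref{Lag}) on the light ray is $\varphi/\sqrt{4\pi}$. Let $\M_0$ be generated by the $e^{iJ(f)}$ with real $f\in C_c^\infty(\R_+)$. This is also the wedge algebra of the free massive field, and $\M_0'$ is generated in the same way by $\R_-$.

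Let $\D_0$ be the span of the vectors
\[
\Psi_h=\int h(x_1,\dots,x_n)\,\no{J(x_1)\cdots J(x_n)}\,\Omega\,d^nx,\qquad h\in\mathscr S(\R^n),\quad n\ge0.
\]
The light-front Hamiltonian of (\ref{Lag}) is the sesquilinear form on $\D_0$
\begin{equation}\label{h}
\hh_{\beta,\mu}=\frac{\mu^2}{2\pi\beta^2}\int\big(\no{\cosh\beta\varphi(x)}-1\big)\,dx .
\end{equation}
Only finitely many Wick powers contribute to a matrix element, and each is $O(|x|^{-2})$. So the form is well defined and continuous in the test functions $h$, and no cutoff is needed. It is not evident that it is bounded below or closable.

Let $\mathcal E_c=e^{c\varphi_+(0)}\Omega$, regarded as a functional on $\D_0$. For real $c$,
\begin{equation}\label{Ec}
\langle\mathcal E_c,\no{J(x_1)\cdots J(x_n)}\Omega\rangle=\prod_j\frac{-c}{x_j+i0}.
\end{equation}
Using $[\varphi_-(x),J(0)]=(x-i0)^{-1}$ and closing the $x$-contour in the upper half plane, one finds $\hh_{\beta,\mu}\Omega=0$ and
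\begin{align}
[\hh_{\beta,\mu},J(f)]&=\frac{i\mu^2}{\beta}\int f(x)\,\no{\sinh\beta\varphi(x)}\,dx,\label{hJ}\\
\hh_{\beta,\mu}T(f)\Omega&=-\frac{\mu^2(2+\beta^2)}{8\pi\beta^2}\,P_+\hat f(P_+)\,(\mathcal E_\beta+\mathcal E_{-\beta}).\label{hT}
\end{align}

\subsection{Form factors}\label{FF}
Let $r(\theta)=1+i\sigma/\sinh\theta$. The function $w=\log|r|\ge0$ has the Fourier transform
\[
\hat w(k)=\frac{2\pi}{k}\,\frac{\sinh\frac{\pi Bk}2\,\sinh\frac{\pi(1-B)k}2}{\sinh\frac{\pi k}2}>0 .
\]
For $0<{\rm Im}\,\theta<2\pi$ we put
\[
\varrho(k)=\frac{e^{\pi k}\,\hat w(k)}{2\cosh^2\frac{\pi k}2},\qquad G(\theta)=\int\frac{dk}{2\pi}\,\varrho(k)e^{ik\theta},\qquad F=e^{-G}.
\]
Note that $\varrho(0)=\pi^2/Q^2$. The function $F$ is the minimal form factor \cite{FMS}. It is meromorphic and tends to $1$ as ${\rm Re}\,\theta\to\pm\infty$. In the closed strip it has no poles, and its only zeros are simple ones at $0$ and $2\pi i$. Moreover,
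\begin{equation}\label{Frel}
F(2\pi i-\theta)=F(\theta)=S(\theta)F(-\theta),\qquad F(\theta)F(\theta+i\pi)\,r(\theta)=1 .
\end{equation}
Put $n_0=(2\pi\sigma F(i\pi))^{-1/2}$. For $\ell\in\{\pm1\}^n$ let $\theta_j^\ell=\theta_j$ if $\ell_j=1$ and $\theta_j^\ell=\theta_j-i\pi$ if $\ell_j=-1$, and let
\[
\Pi_\ell(\theta)=\prod_{j<k}F(\theta_{jk})\Big(1+\frac{\ell_j-\ell_k}{2}\,\frac{i\sigma}{\sinh\theta_{jk}}\Big).
\]
This function is smooth and bounded on $\R^n$. For $y$ bounded on $\R\cup(\R-i\pi)$ we define a generalized vector $V^y$ by
\begin{equation}\label{V}
\langle V^y|\theta_1,\dots,\theta_n\rangle=n_0^n\sum_\ell\Pi_\ell(\theta)\prod_j(-i\ell_j)\,e^{i\pi\ell_jy(\theta_j^\ell)/Q}.
\end{equation}
For constant $y=a$ these are the boost invariant form factors of \cite{KM,Lu}. Let $V'=\partial_aV^a|_{a=0}$. We need the known identities
\begin{equation}\label{ident}
V^0=\Omega,\qquad V^{-a}=(-1)^NV^a,\qquad M^2V'=\frac{\pi}{2Q\sigma}\,(V^\beta-V^{-\beta});
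\end{equation}
see \cite{KM,BK}. After cancelling $\prod F(\theta_{jk})$ they are identities between rational functions of $p_1,\dots,p_n$, so no convergence is involved.

\section{A Gaussian representation of the deformed fields}\label{gauss}
\subsection{The intertwiner}
Let $\FF$ be the Bose Fock space over $L^2(\R,\varrho(k)dk/2\pi)$, with vacuum $\Omega_\FF$ and fields $\Phi[\eta]=b^*(\eta)+b(\eta)$. Boosts act on $\FF$ by second quantization of $e^{-ikt}$. The vectors $e_\zeta(k)=e^{-ik\zeta}$, $-\pi<{\rm Im}\,\zeta<0$, satisfy $\langle e_\zeta,e_{\zeta'}\rangle=G(\bar\zeta-\zeta')$. The boundary values $\Phi(\theta)=\Phi[e_\theta]$ and $\tilde\Phi(\theta)=\Phi[e_{\theta-i\pi}]$ commute with each other, since $G(i\pi+\theta)$ is real.

Fix $\chi\propto\exp(-\cosh(\theta/4))$ with $\int\chi=1$. For an interval $I$ let $\chi_I=1_I*\chi$, so that $\chi_\R=1$. If $I$ is bounded and $y=a\chi_I$, define $\eta$ by $\bar\eta=\pi\hat y/(Q\varrho)$. Since $\chi$ is analytic and decreasing in $|{\rm Im}\,\theta|<2\pi$, and $\varrho(0)=\pi^2/Q^2$, we have
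\begin{equation}\label{eta}
\langle\eta,e_\zeta\rangle=\frac\pi Q\,y(\zeta),\qquad \|\eta\|^2=|a|^2\big(|I|+O(1)\big).
\end{equation}

\begin{proposition}\label{iota}
For real $a$ there are linear maps $\iota_a:\D\to\FF$ which intertwine the boosts, map $\Omega$ to $\Omega_\FF$, and have the following properties.
\begin{description}
\item[a)] $\langle\iota_aX\Omega,\iota_aY\Omega\rangle=\langle V^a,X^*Y\Omega\rangle$ for $X,Y$ in the algebra generated by $\PP$ and $\PP'$.
\item[b)] $\iota=\iota_0$ extends to an isometry, and $V^y=\iota^*e^{b^*(\eta)}\Omega_\FF$ for $y$ and $\eta$ as in (\ref{eta}).
\item[c)] If moreover $y$ is real on $\R$, then $\iota^*h(\Phi[\eta])\,\iota\in\M'$ for every bounded Borel function $h$.
\end{description}
\end{proposition}
\begin{pf}
With $\lambda=-ie^{i\pi a/Q}$ put
\[
\psi^*(\theta)=\lambda n_0\,\no{e^{i\Phi(\theta)}},\qquad \tilde\psi(\theta)=\bar\lambda n_0\,\no{e^{-i\tilde\Phi(\theta)}},
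\]
and let $\psi,\tilde\psi^*$ be the adjoints. By Wick's theorem, a product of these fields applied to $\Omega_\FF$ is an exponential vector times factors $F^{\pm1}$. It is the boundary value of a polynomially bounded analytic function, hence a vector-valued tempered distribution. The fields with and without tilde commute. By (\ref{Frel}),
\[
\frac1{F(\theta+i0)}-\frac{S(-\theta)}{F(-\theta+i0)}=F(i\pi+\theta)\big(r(\theta+i0)-r(\theta-i0)\big)=n_0^{-2}\delta(\theta).
\]
Therefore $\psi^*$ and $\psi$ satisfy the relations (\ref{ZF}). Define
\begin{equation}\label{defiota}
\iota_a|\theta_1,\dots,\theta_n\rangle=\sum_{K\subset\{1,\dots,n\}}S_K\prod_{j\in K}\psi^*(\theta_j)\prod_{k\notin K}\tilde\psi(\theta_k)\,\Omega_\FF .
\end{equation}
The first product is in increasing and the second in decreasing order, and $S_K$ is the product of $S(\theta_{kj})$ over $k<j$ with $k\notin K$, $j\in K$. Wick's theorem and (\ref{Frel}) turn the right hand side into
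\begin{equation}\label{wick}
n_0^n\sum_\ell\Pi_\ell(\theta)\prod_j(-i\ell_j)e^{i\pi\ell_ja/Q}\;\exp b^*\Big(i\sum_j\ell_je_{\theta_j^\ell}\Big)\Omega_\FF .
\end{equation}
This expression has the exchange symmetry of $|\theta_1,\dots,\theta_n\rangle$. So $\iota_a$ is well defined and continuous on $\D$.

We claim that for ${\rm supp}\,u\subset W_+$
\begin{equation}\label{inter}
\iota_a\,\phi(u)=\big(\psi^*(u^+)+\psi(u^-)\big)\,\iota_a .
\end{equation}
By (\ref{defiota}), $\iota_az^\dagger(u^+)|\theta_1,\dots,\theta_n\rangle$ equals $\psi^*(u^+)\iota_a|\theta_1,\dots,\theta_n\rangle$ plus
\[
\sum_KS_K\int d\theta\,u^+(\theta)\prod_{j\in K}S(\theta-\theta_j)\prod_{j\in K}\psi^*(\theta_j)\prod_{k\notin K}\tilde\psi(\theta_k)\;\tilde\psi(\theta)\Omega_\FF .
\]
Since $\tilde\psi(\theta)\Omega_\FF=\psi(\theta-i\pi)\Omega_\FF$, the integrand is analytic for $0<{\rm Im}\,\theta<\pi$. Shifting the contour by $i\pi$ replaces $u^+$, $S(\theta-\theta_j)$ and $\tilde\psi(\theta)$ by $u^-$, $S(\theta_j-\theta)$ and $\psi(\theta)$. Now commute $\psi(\theta)$ to the left by (\ref{ZF}). This gives $\psi(u^-)\iota_a|\theta_1,\dots,\theta_n\rangle$ minus the contraction terms
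\[
\sum_ju^-(\theta_j)\prod_{i<j}S(\theta_{ij})\;\iota_a|\theta_1,\dots,\hat\theta_j,\dots,\theta_n\rangle=\iota_a\,z(u^-)|\theta_1,\dots,\theta_n\rangle ,
\]
and (\ref{inter}) follows. The antiunitary $\eta(k)\mapsto e^{-\pi k}\overline{\eta(-k)}$ exchanges $\Phi$ and $\tilde\Phi$. By (\ref{wick}), $\iota_a$ intertwines $\Gamma$ with its second quantization. Hence $\iota_a\phi'(u)=(\tilde\psi(u^+)+\tilde\psi^*(u^-))\iota_a$ for ${\rm supp}\,u\subset W_-$.

So $\iota_a$ intertwines $\PP$ and $\PP'$ with commuting $*$-representations. By (\ref{wick}), $\langle\Omega_\FF,\iota_a\Psi\rangle=\langle V^a,\Psi\rangle$, which proves a). Since $V^0=\Omega$, the map $\iota$ is isometric on $\PP\Omega$ and hence on $\D$. The formula in b) follows from (\ref{wick}) and (\ref{eta}).

If $y$ is real on $\R$, then $\Phi[\eta]$ commutes with $\Phi(\theta)$, so its Weyl operators commute with $\psi$ and $\psi^*$. By (\ref{inter}), the bounded operator $\iota^*h(\Phi[\eta])\iota$ commutes weakly with $\phi(u)$ on the core $\D$. This proves c).
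\end{pf}

\subsection{Estimates}
The first estimate says that dense configurations are negligible. It is a rough form of the bound in \cite{Ko}.

\begin{lemma}\label{dense}
If $\theta_1,\dots,\theta_n$ lie in an interval of length $L\ge2$, then
\[
|\Pi_\ell(\theta)|\le\exp\big(Cn\log L-cn^2/L^3\big).
\]
\end{lemma}
\begin{pf}
By (\ref{Frel}), $-\log|\Pi_\ell|=\sum_{j<k}\big(\delta_{\ell_j\ell_k}w(\theta_{jk})-G(i\pi+\theta_{jk})\big)$. Let $w_\varepsilon\ge0$ be the function $w$ with $B$ replaced by $\varepsilon<B$. Then $w-w_\varepsilon$ is continuous, of positive type, and equal to $O(\log\frac1\varepsilon)$ at $0$. We replace $w$ by this smaller function and add the diagonal terms. Put $\rho_\pm(k)=\sum_{\ell_j=\pm1}e^{ik\theta_j}$ and $\rho=\rho_++\rho_-$. Using $|\rho_+|^2+|\rho_-|^2\ge\frac12|\rho|^2$ we get
\[
-\log|\Pi_\ell|\ge\frac14\int\frac{dk}{2\pi}\Big(\hat w(k)\tanh^2\frac{\pi k}2-\hat w_\varepsilon(k)\Big)|\rho(k)|^2-Cn\log\frac1\varepsilon .
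\]
For small $\varepsilon$, the explicit formula for $\hat w$ shows that the bracket is nonnegative for $|k|\ge1$ and at least $ck^2-C\varepsilon$ for $|k|\le1$. Also $|\rho|\le n$ everywhere, and $|\rho(k)|\ge n/2$ for $|k|\le1/L$. Now take $\varepsilon$ to be a small multiple of $L^{-3}$.
\end{pf}

Let $E_\Lambda$ be the projection onto the configurations with all rapidities in $\Lambda$, and put
\[
\|\Psi\|_\nu=\|(1+P_+)^\nu(1+P_-)^\nu\Psi\| .
\]

\begin{lemma}\label{window}
Let $\Lambda$ be an interval of length $L\ge2$ and $\Lambda'$ its $\sqrt L$-neighbourhood. The following estimates hold uniformly in the interval $I\subset\R$ and locally uniformly in $a\in\mathbb C$.
\begin{description}
\item[a)] $\|E_\Lambda(V^{a\chi_I}-V^{a\chi_{I\cap\Lambda'}})\|\le C_ke^{-kL}$ for every $k$. The same holds for the derivatives at $a=0$.
\item[b)] $\|E_\Lambda V^{a\chi_I}\|\le C_\varepsilon e^{(|a|^2/2+\varepsilon)L}$ for every $\varepsilon>0$.
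\item[c)] $|\langle V^{a\chi_I},\Psi\rangle|\le C_\nu\|\Psi\|_\nu$ for $\nu>|a|^2/2$.
\end{description}
\end{lemma}
\begin{pf}
On $\Lambda\cup(\Lambda-i\pi)$ we have $|\chi_I-\chi_{I\cap\Lambda'}|\le\delta:=C\exp(-ce^{\sqrt L/4})$. By Lemma \ref{dense}, the norm in a) is at most
\[
\delta\sum_n\exp(Cn\log L-cn^2/L^3)\le\delta\exp(CL^3\log^2L).
\]
This proves a), with Cauchy's formula for the derivatives. By Proposition \ref{iota}~b) and (\ref{eta}), $\|V^{a\chi_{I\cap\Lambda'}}\|^2\le e^{|a|^2(L+2\sqrt L+C)}$, which gives b). If $P_+\le e^j$ and $P_-\le e^k$, all rapidities lie in $[-k,j]$. So c) follows from b) by summing over $j$ and $k$.
\end{pf}

For $f\in C_c^\infty(\R)$ we now define
\[
\xi_f=-\int f'(x)U(x)V'\,dx=iP_+\hat f(P_+)V' .
\]

\begin{lemma}\label{xi}
Let $0<\gamma<1-\beta^2/2$ and let $f$ be real.
\begin{description}
\item[a)] $\xi_f$ lies in the domain of $P_-^\gamma$. There is a constant $0<\kappa\le1$ with $\|\xi_f\|^2=\kappa^2\int_0^\infty p\,|\hat f(p)|^2dp$.
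\item[b)] If ${\rm supp}f\subset(x_1,x_2)$, then $\xi_f$ is a limit of vectors $A\Omega$ with $A=A^*\in\M(x_1)\cap\M(x_2)'$.
\item[c)] If ${\rm supp}f\subset\R_-$, there are $A_L=A_L^*\in\M'$, $L\in\mathbb N$, with $\omega(A_L)=0$, $\|A_L\|\le CL$ and $\|A_L\Omega-\xi_f\|\le Ce^{-\gamma L}$.
\end{description}
\end{lemma}
\begin{pf}
a) By boost invariance, the measure $|V'|^2$ on configurations is the product of $dP_+/P_+$ and a nonzero measure $\mathfrak m$ on configurations modulo boosts. Let $\kappa^2$ be the total mass of $\mathfrak m$. Since $\partial_aV^{a\chi_{\Lambda'}}|_{a=0}=\iota^*\eta$, with $\eta$ belonging to $y=\chi_{\Lambda'}$, Lemma \ref{window}~a) gives
\[
\int\big(L-(\max\theta_j-\min\theta_j)\big)_+\,d\mathfrak m=\|E_\Lambda V'\|^2\le L+o(L).
\]
Hence $\kappa\le1$. By the last identity in (\ref{ident}) and Lemma \ref{window}~b) with $\Lambda=[-L,1]$,
\[
\int_{M^2\le e^L}M^4\,d\mathfrak m\le C_\varepsilon e^{(\beta^2+\varepsilon)L}.
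\]
So $\int M^{4\gamma}d\mathfrak m<\infty$. As $P_-=M^2/P_+$ and $\gamma<1$, a) follows.

b) By Proposition \ref{iota}~a), the functional $\langle V^a,\cdot\,\Omega\rangle$ is hermitian on the algebra generated by $\PP$ and $\PP'$. Differentiating in $a$ and translating, we find that $\langle\xi_f,\cdot\,\Omega\rangle$ is hermitian on the algebra generated by $\PP(x_2)$ and $\PP'(x_1)$. Summing exponential series, it is hermitian on $\mathcal R=\M(x_2)\vee\M(x_1)'$. Since $\Omega$ is cyclic for $\mathcal R$, this means that $\xi_f\in\overline{\mathcal R'_{\rm sa}\Omega}$ \cite{RvD}.

c) Let $\Lambda=[-2L,2L]$ and let $\eta$ belong to $y=\chi_{\Lambda'}$. Let $t_L$ be the identity function truncated at $\pm CL$, and $A_L^0=\iota^*t_L(\Phi[\eta])\iota\in\M'$. The variable $\Phi[\eta]$ is Gaussian with variance $O(L)$, so $\|A_L^0\Omega-\iota^*\eta\|\le Ce^{-L}$. Take a real $h\in C_c^\infty(\R_-)$ with $\int h=1$ and put
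\[
A_L=-\int f'(x)\,e^Lh(e^Ls)\,A_L^0(x,s)\,dx\,ds .
\]
Then $A_L\Omega=iP_+\hat f(P_+)\hat h(-e^{-L}P_-)\,\iota^*\eta+O(e^{-L})$. Where $P_+>e^{2L}$ or $P_->e^{2L}$, the multiplier is $O(e^{-kL})$ for every $k$. Elsewhere we may replace $\iota^*\eta$ by $V'$, by Lemma \ref{window}~a). Finally, by a), dropping $\hat h$ and the restriction on $P_\pm$ costs $O(e^{-\gamma L})$.
\end{pf}

\section{The deformed model on a light ray}\label{ray}
\subsection{The current}
Let $\HH^\infty$ be the Fr\'echet space of smooth vectors for $P_+$, and $E_{<\tau}$ the spectral projection of $P_+$ for $[0,\tau)$. We call a bounded operator $X$ smooth if $x\mapsto X(x)$ is smooth in norm.

\begin{proposition}\label{current}
There is a hermitian operator-valued tempered distribution $J$ on $\HH^\infty$ with $J(f)\Omega=\xi_f/\kappa$. It is odd under $(-1)^N$, covariant under translations and dilations of the light ray, and satisfies the commutation relations of the current in Section \ref{LF}. Its annihilation part at a point, and all derivatives thereof, are bounded by powers of $1+P_+$. If ${\rm supp}f\subset(x_1,x_2)$, then $J(f)$ commutes with the smooth elements of $\M(x_2)$ and of $\M(x_1)'$.
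\end{proposition}
\begin{pf}
\textit{Step 1: the commutator.} For $X\in\M$ and real $f_1,f_2\in C_c^\infty(\R_-)$ put
\[
d_X(f_1,f_2)=\langle\xi_{f_1},(X-\omega(X))\xi_{f_2}\rangle-\langle\xi_{f_2},(X-\omega(X))\xi_{f_1}\rangle .
\]
We show that $d_X=0$, by the L\"uscher--Mack argument. By Lemma \ref{xi}~b), $d_X$ is supported on the diagonal. So locally $d_X=\sum_k\int d_k\,f_1f_2^{(k)}$ with finitely many distributions $d_k$. Averaging $X$ over positive translations mollifies the $d_k$, so we may assume that they are smooth.

Shrink $f_1$ and $f_2$ by a factor $\lambda$ around a point $x_0<0$. This amounts to boosting $X\in\M(x_0)$ around $x_0$, so $d_X\to0$ as $\lambda\to0$. The $k$-th term scales like $\lambda^{1-k}d_k(x_0)$. Starting from the highest $k$, we get $d_k=0$ for $k\ge1$. Antisymmetry gives $d_0=0$.

\textit{Step 2: a domain.} Let $f$ and $A_L$ be as in Lemma \ref{xi}~c), and $X\in\M$. The function $(A_{L+1}-A_L)U(z)X\Omega$ is analytic in the upper half plane and bounded by $CL\|X\|$. For real $z\ge0$ it equals $X(z)(A_{L+1}-A_L)\Omega$ and is bounded by $Ce^{-\gamma L}\|X\|$. By the two-constants theorem it is bounded by $CL\|X\|e^{-\gamma L(1-\arg z/\pi)}$. Hence
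\[
J(f)U(z)X\Omega:=\kappa^{-1}\lim_{L\to\infty}A_LU(z)X\Omega
\]
exists, is analytic in $z$, and is bounded by $C\|X\|(\pi-\arg z)^{-2}$. It is determined by its values $\kappa^{-1}X(z)\xi_f$ for large real $z$. So $J(f)$ does not depend on the choice of $A_L$. It is linear in $f$, covariant and odd, and by translation it is defined for all $f\in C_c^\infty(\R)$.

Let $\D_1$ be the span of the vectors $h(P_+)X\Omega$ with $h\in C_c^\infty(\R)$ and $X\in\M$. They are integrals of $U(t+i)X\Omega$ against Schwartz functions of $t$. So for $\Psi\in\D_1$ the limit $J(f)(x)\Psi=\kappa^{-1}\lim_LA_L(x)\Psi$ exists, uniformly in $x\le0$, and is polynomially bounded in $x$. In particular $J(f)$ is symmetric on $\D_1$, and $J(f)(x)\Psi\to0$ weakly as $x\to-\infty$. For $k\in\mathscr S(\R)$ we put $J(k*f)=\int k(x)J(f)(x)dx$. Continuing Step 1 analytically in both vectors, we obtain for $\Psi,\Psi'\in\D_1$
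\begin{equation}\label{wccr}
\langle J(\bar f_1)\Psi,J(f_2)\Psi'\rangle-\langle J(\bar f_2)\Psi,J(f_1)\Psi'\rangle=2\pi i\int f_2'f_1\,dx\cdot(-1)\,\langle\Psi,\Psi'\rangle ,
\end{equation}
the constant being the vacuum value given by Lemma \ref{xi}~a). This also holds for the test functions $k*f$.

\textit{Step 3: energy bounds.} We argue as in \cite{BSM}. Let $h=k*f$ with $\hat k$ supported in $(-\infty,-\lambda]$, so that $J(h)$ lowers $P_+$ by at least $\lambda$. Let $c_\tau$ be the norm of $J(h)$ on $\D_1\cap E_{<\tau}\HH$, which is dense in $E_{<\tau}\HH$. Then $c_\tau=0$ for $\tau\le\lambda$. Taking adjoints and using (\ref{wccr}),
\[
c_{\tau+\lambda}^2\le\|J(\bar h)E_{<\tau}\|^2\le c_\tau^2+\|J(\bar h)\Omega\|^2 .
\]
Therefore
\begin{equation}\label{bsm}
\|J(h)E_{<\tau}\|^2\le\frac\tau\lambda\,\|J(\bar h)\Omega\|^2,\qquad \|J(\bar h)E_{<\tau}\|^2\le\Big(1+\frac\tau\lambda\Big)\|J(\bar h)\Omega\|^2 .
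\end{equation}
Decompose $f$ dyadically in frequency. The piece at frequency $\lambda$ creates a vector of norm $O(\lambda)$ as $\lambda\to0$, and of rapidly decreasing norm as $\lambda\to\infty$. So the bounds (\ref{bsm}) are summable. Between vectors of $\D_1$, the sum differs from $J(f)(x)$ by a function of $x$ with Fourier support $\{0\}$, that is, by a polynomial. This polynomial tends to $0$ as $x\to-\infty$ and therefore vanishes.

Thus $\|J(f)E_{<\tau}\|\le C_f(1+\tau)^{1/2}$, where $C_f$ is a Schwartz seminorm. By covariance $J$ extends to a tempered distribution on $\HH^\infty$, and (\ref{wccr}) becomes the canonical commutation relation. Summing the first bound in (\ref{bsm}) over dyadic $\lambda\le\tau$ gives the assertion on the annihilation part.

\textit{Step 4: locality.} Let $X\in\M(x_2)$ and $Y\in\M(x_1)'$ be smooth. By construction $J(f)X\Omega=X\xi_f/\kappa$. By Lemma \ref{xi}~b), $\langle Y\Omega,X\xi_f\rangle=\langle Y\xi_f,X\Omega\rangle$, so also $J(f)Y\Omega=Y\xi_f/\kappa$. The vectors $X\Omega$, and likewise the vectors $Y\Omega$, form a dense subspace invariant under a half-line of translations. Hence they are dense in $\HH^\infty$, and the commutation follows.
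\end{pf}

\subsection{Completeness}
It remains to show that $J$ generates the whole Hilbert space. We call a sesquilinear form $O$ on $\HH^\infty$ a \textit{local field of dimension $d$} if it is bounded by a power of $1+P_+$, homogeneous of degree $d$ under dilations, and satisfies
\begin{equation}\label{loc}
\langle\Omega,O\phi(u)\Psi\rangle=\langle\phi(\bar u)\Omega,O\Psi\rangle,\qquad \langle\Omega,O\phi'(v)\Psi\rangle=\langle\phi'(\bar v)\Omega,O\Psi\rangle
\end{equation}
for all finite particle vectors $\Psi\in\HH^\infty$ and all $u,v$ supported in $W_+$ and $W_-$, respectively. Its form factors are $O_n(\theta)=\langle\Omega,O|\theta_1,\dots,\theta_n\rangle$.

The Wick monomials in $J$ and its derivatives at $x=0$ are local fields. Indeed, by Proposition \ref{current} they are limits of point-split products, which commute with the smooth elements of $\M(x)$ and $\M(-x)'$ for $x>0$. Differentiating translation averages of $e^{it\phi(u)}$ and $e^{it\phi'(v)}$ at $t=0$ gives (\ref{loc}).

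\begin{lemma}\label{lowest}
Let $O$ be a local field of dimension $d$ with $O_k=0$ for $k<n$, where $n\ge1$. Then
\[
O_n=R(p_1,\dots,p_n)\prod_{j<k}F(\theta_{jk}),
\]
where $R$ is a symmetric homogeneous polynomial of degree $d$ which is divisible by $p_1\cdots p_n$. For $n=2$ one has $\langle\theta_1|O|\theta_2\rangle=O_2(\theta_1+i\pi,\theta_2)$.
\end{lemma}
\begin{pf}
Let $\underline\theta=(\theta_2,\dots,\theta_n)$ range over a compact set $K$. Consider the function of $p\in\R$ which equals $O_n(\theta,\underline\theta)$ at $p=e^\theta$ and $\langle\theta|O|\underline\theta\rangle$ at $p=-e^\theta$. After integration against an element of $L^2(K)$, it lies in $(p+i)^{k}L^2(dp)$ for some fixed $k$.

Use the first equation in (\ref{loc}) with $u\to f'(x)\delta(s)$, $f\in C_c^\infty(\R_+)$. The term containing $O_{n-2}$ drops out, and we find that the above function annihilates all $\hat f$. So it is the boundary value of an $L^2(K)$-valued function $\mathcal G$ which is analytic in the upper half plane, with
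\[
\|\mathcal G(p)\|\le C(1+|p|)^k|{\rm Im}\,p|^{-1/2}.
\]
The second equation in (\ref{loc}) gives such a function in the lower half plane. It has the same boundary values for $p<0$, while those for $p>0$ are multiplied by $\prod_{j\ge2}S(\theta_j-\theta)$. Thus $\mathcal G$ is analytic for $0<{\rm Im}\,\theta<2\pi$. By (\ref{Frel}),
\[
\mathcal G(p)\prod_{j\ge2}\frac{p-p_j}{F(\theta-\theta_j)}
\]
has equal boundary values on the two sides of $\R_+$. It is therefore analytic on $\mathbb C\setminus\{0\}$. By the growth bound it is a Laurent polynomial whose degrees are bounded independently of $K$.

The function $R=O_n/\prod F(\theta_{jk})$ is symmetric. We have shown that $R\prod_{j<k}(p_j-p_k)$ is a Laurent polynomial of bounded degree in each variable, and hence in all of them. Being antisymmetric, it is divisible by $\prod(p_j-p_k)$, so $R$ is a Laurent polynomial. Square integrability with respect to $dp_j/p_j$ near $0$ allows only positive powers of $p_j$. The last statement is the definition of $\mathcal G$ on $\R_-$.
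\end{pf}

Let $\mathcal K$ be the span of $\Omega$ and of the vectors $h(P_+)O^*\Omega$, where $O$ is a Wick monomial and $h\in C_c^\infty(\R_+)$.

\begin{lemma}\label{core}
Let $A\ge1$ be a function of the configuration such that $\mathcal K$ lies in the domain of multiplication by $A$. Then $\mathcal K$ is a core for $A$. In particular, $\mathcal K$ is dense in $\HH$.
\end{lemma}
\begin{pf}
For $d\geq1$ let $\mathcal V_d$ be the space of sequences $(O_n)$ of local fields of dimension $d$. The polynomials in Lemma \ref{lowest} are counted by the partitions of $d$ into exactly $n$ parts. Filtering by the lowest nonvanishing form factor, we see that $\dim\mathcal V_d$ is at most the number of partitions of $d$. The Wick monomials give exactly that many independent elements. Hence they span $\mathcal V_d$, and every polynomial allowed by Lemma \ref{lowest} occurs. In particular, for each $n$ there is a Wick polynomial with $O_n\neq0$ almost everywhere.

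For odd $k$ let $I_k=\sum_jp_j^k\le P_+^k$. The commutator $[I_k,\phi(u)]$ is a multiple of $\phi(\partial_x^ku)$, and the same holds for $\phi'$. So $[I_k,O]$ is a local field whenever $O$ is. It follows that $I_k\mathcal K\subset\mathcal K$.

The functions $I_k$ separate configurations, and they are bounded where $P_+$ is bounded. By the Stone--Weierstrass theorem, the closure of $\mathcal K$ in the norm $\|A\,\cdot\,\|$ is invariant under multiplication by all bounded measurable functions. It is therefore the weighted $L^2$-space of a measurable set of configurations. By the previous paragraph, the complement of this set is a null set.
\end{pf}

\begin{theorem}\label{thmA}
Let $0<g^2<8\pi$. There is a unitary $W:\HH\to\HH_0$ which preserves the vacuum, intertwines $P_+$ and the boosts, and satisfies $W\M W^*=\M_0$. The vacuum is cyclic for every double cone algebra.
\end{theorem}
\begin{pf}
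By Proposition \ref{current}, $J$ generates a Fock representation from $\Omega$. Its space contains $\mathcal K$, so it is all of $\HH$ by Lemma \ref{core}. This defines $W$. For real $f$ the operator $J(f)$ is essentially selfadjoint on $\HH^\infty$. Its locality gives $W^*\M_0W\subset\M$ and $W^*\M_0'W\subset\M'$, hence equality. Every double cone algebra contains a translate of the algebra which $J$ generates in an interval, and $\Omega$ is cyclic for the latter.
\end{pf}

The triple $(\M,U(\cdot,0),\Omega)$ is also the chiral component of the scaling limit considered in \cite{BLM}. So Theorem \ref{thmA} identifies that limit with the free current. From now on we identify $\HH$ and $\HH_0$ by $W$.

\section{The Hamiltonian of the deformed model}\label{ham}
Throughout this section $\beta<1$, that is, $g^2<4\pi$. Then $1-\beta^2/2>1/2>\beta^2/2$.

\subsection{Regularity}
Since $\M(x,s)\subset\M(x)$ for $s\ge0$, we have the following one-sided locality:
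\begin{equation}\label{oneside}
J(f_1)(0,s_1)\ \text{and}\ J(f_2)(0,s_2)\ \text{commute strongly if}\ {\rm supp}f_1<{\rm supp}f_2\ \text{and}\ s_1\le s_2 .
\end{equation}

\begin{lemma}\label{reg}
For $\gamma<1-\beta^2/2$, the map $h\mapsto\|\Psi_h\|_\gamma$ is a continuous seminorm on $\mathscr S(\R^n)$. The space $\D_0$ is a core for $P_-^{1/2}$.
\end{lemma}
\begin{pf}
Let $f$ be real with $\int f=1$ and with support of length $\varepsilon$. Let $J_1,\dots,J_n$ be translates of $J(f)$ with disjoint supports, numbered from left to right, and let $J_k^s=J_k(0,s)$, $0<s\le1$. Then
\[
(U(0,s)-1)J_1\cdots J_n\Omega=\sum_kY_k(J_k^s-J_k)\Omega,\qquad Y_k=J_1\cdots J_{k-1}J^s_{k+1}\cdots J^s_n .
\]
By (\ref{oneside}), the factors of $Y_k$ commute with each other and with $J_k$ and $J_k^s$. All of them are Gaussian in the vacuum. So $\|Y_k^m(J_k^s-J_k)\Omega\|\le C_m$ for every $m$, independently of the positions and of $s$. By H\"older's inequality for the spectral measure of $Y_k$,
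\[
\|Y_k(J_k^s-J_k)\Omega\|\le C_m^{1/m}\,\|(J_k^s-J_k)\Omega\|^{1-1/m}.
\]
By Lemma \ref{xi}~a), this is at most $Cs^\gamma$ for any $\gamma<1-\beta^2/2$, if $m$ is large.

Now let $\Psi(z)=\no{J(f)(z_1)\cdots J(f)(z_n)}\Omega$. This function is bounded and analytic in the product of upper half planes. We have shown that $\|(U(0,s)-1)\Psi(z)\|\le Cs^\gamma$ at the real points where the supports are disjoint. Seen from a point with all ${\rm Im}\,z_j=1$, the remaining real points have Poisson measure at most $n^2\varepsilon$. By subharmonicity, the bound $Cs^{\gamma(1-n^2\varepsilon)}$ holds at all such points. Since $\varepsilon$ is arbitrary, $\|P_-^\gamma\Psi(z)\|$ is bounded on ${\rm Im}\,z_j=1$ for any given $\gamma<1-\beta^2/2$, provided $\varepsilon$ is small.

If $\hat h$ is supported in the unit cube, we divide it by $\prod_j\hat f(p_j)e^{-p_j}$. This writes $\Psi_h$ as an integral of these $\Psi(z)$ against a Schwartz function. General $h$ are treated by a dyadic decomposition and dilation covariance. Powers of $P_+$ act on $h$ as derivatives. This proves the first statement. The second follows from $\mathcal K\subset\D_0$ and Lemma \ref{core}.
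\end{pf}

\subsection{The exponential fields}
By Lemmas \ref{window}~c) and \ref{reg}, $V^a$ is a continuous functional on $\D_0$ for $|a|^2<2-\beta^2$, and it depends analytically on $a$. We shall identify it with a free exponential. Let $\mathcal Q_\pm$ be the polynomial algebras of the $J(f)$ with $f\in C_c^\infty(\R_\pm)$.

\begin{lemma}\label{gns}
Let $a$ be real with $|a|\le\frac14$. There are maps $\mathcal Q_\pm\ni X\mapsto[X]\in\FF$ which intertwine the boosts, with $[1]=\Omega_\FF$, such that
\[
\langle V^a,X^*Y\Omega\rangle=\langle[X],[Y]\rangle
\]
whenever one of $X,Y$ lies in $\mathcal Q_+$ and the other in $\mathcal Q_-$.
\end{lemma}
\begin{pf}
For an operator $X$ belonging to one of the wedges $W_\pm$, and $h\in C_c^\infty$ supported in that wedge, put $X_h=\int h(x,s)X(x,s)dx\,ds$. For $X$ in $\PP$ or $\PP'$ let $[X]_h=\iota_aX_h\Omega$. By Proposition \ref{iota}~a),
\begin{equation}\label{gram}
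\langle[X]_h,[Y]_{h'}\rangle=\langle V^a,X_h^*Y_{h'}\Omega\rangle ,
\end{equation}
for $X$ and $Y$ on either side. The overall translation on the right is smeared with a test function. So by Lemma \ref{window}~c), the right hand side converges whenever the vectors $X^*Y(x,s)\Omega$ converge in norm, boundedly for $(x,s)$ in compact sets. This allows us to extend $[X]_h$ and (\ref{gram}) in three steps:
\begin{itemize}
\item to polynomials in the $e^{i\phi(u)}$ or $e^{i\phi'(v)}$, by power series;
\item to $\M$ and $\M'$, by Kaplansky's theorem;
\item to $\mathcal Q_\pm$, since $(e^{itJ(f)}-1)/it\to J(f)$ on $\HH^\infty$.
\end{itemize}

Next we remove the smearing. Let $\int h=1$, let $h_L$ be $h$ contracted by $e^{-L}$ with the same integral, and put $D=X_{h_{L+1}}-X_{h_L}$ for $X\in\mathcal Q_\pm$. By Lemma \ref{reg}, $\|D\Omega\|\le Ce^{-L/2}$. Products of translates of $X$ and $X^*$ are uniformly controlled by the $P_+$-bounds. Hence
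\[
\|D^*D\Omega\|^2=\langle D\Omega,DD^*D\Omega\rangle\le Ce^{-L/2},\qquad \|(1+P_++P_-)^2D^*D\Omega\|\le Ce^{2L}.
\]
Interpolation gives $\|D^*D\Omega\|_{1/20}\le Ce^{-cL}$. Since $a^2/2<1/20$, (\ref{gram}) shows that $[X]=\lim_L[X]_{h_L}$ exists. The same estimate shows that the limit does not depend on $h$, so it is boost covariant.

If $X$ and $Y$ lie on opposite sides, then $X_{h_L}$ and $Y_{h'_{L'}}$ commute by (\ref{oneside}). So each difference can be moved next to $\Omega$. The same two estimates then give $X_{h_L}^*Y_{h_L'}\Omega\to X^*Y\Omega$ in the norm $\|\cdot\|_{1/20}$.
\end{pf}

\begin{proposition}\label{vertex}
There is a real number $\beta_*$ such that $V^{\pm\beta}=\mathcal E_{\pm\beta_*}$ on $\D_0$. Moreover, $|\beta_*|\le\beta$.
\end{proposition}
\begin{pf}
Let $v_n(x_1,\dots,x_n)=\langle V^a,\no{J(x_1)\cdots J(x_n)}\Omega\rangle$. This tempered distribution is a boundary value from the upper half plane in each variable. By boost invariance, $v_1=-c(a)/(x+i0)$ for some number $c(a)$.

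Let first $a$ be real with $|a|\le\frac14$, and smear $x_2,\dots,x_n$ with real test functions supported in $\R_+$. By Lemma \ref{gns}, the resulting distribution in $x_1$ is real for $x_1\ne0$. It is therefore a Laurent polynomial in $x_1+i0$. Test it with $f(x_1/\lambda)$, where ${\rm supp}f\subset\R_-$, and let $\lambda\to0$ or $\lambda\to\infty$. The Wick contractions involving $x_1$ tend to zero. Large boosts in $\FF$ converge weakly to the projection onto $\Omega_\FF$. So by Lemma \ref{gns} both limits exist and equal $v_1(f)\,v_{n-1}$. Hence only the power $x_1^{-1}$ occurs, and $v_n=v_1v_{n-1}$ for $x_2,\dots,x_n>0$. By induction and analyticity,
\[
v_n=\prod_j\frac{-c(a)}{x_j+i0}.
\]
This identity continues analytically to $a=\pm\beta$. The function $c$ is real for real $a$, and odd by (\ref{ident}). In view of (\ref{Ec}), the first claim holds with $\beta_*=c(\beta)$.

For the inequality, take a real $f\in C_c^\infty(\R_+)$ with $\int f(x)dx/x=1$, and let
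\[
f_L(x)=\int_0^Lf(e^{-t}x)\,dt,\qquad Y=J(f_L),\qquad y=\beta\chi_{[-L,0]} .
\]
With $k(x)=f(x)/x$ we have $\widehat{f_L'}(p)=\hat k(p)-\hat k(e^Lp)$, so $\|Y\Omega\|^2=L+O(1)$. By boost covariance,
\[
\langle V^y,Y\Omega\rangle=\int_0^L\langle V^{\beta\chi_{[t-L,t]}},J(f)\Omega\rangle\,dt .
\]
By Lemmas \ref{window} and \ref{reg}, the integrand is bounded. It tends to $\langle V^\beta,J(f)\Omega\rangle=-\beta_*$ as $t$ and $L-t$ tend to infinity. Thus $\langle V^y,Y\Omega\rangle=-\beta_*L+o(L)$.

On the other hand, let $\eta$ belong to $y$ and put $X=\Phi[\eta]$. By Proposition \ref{iota}~c), the compression by $\iota$ of the spectral measure of $X$ commutes with the spectral measure of $Y$. Together they define in the vacuum a joint probability distribution of $X$ and $Y$. Both marginals are centered Gaussians, and
\[
\langle V^y,Y\Omega\rangle=\mathbb E\big[e^{X-\|\eta\|^2/2}\,Y\big].
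\]
By the rearrangement inequality, the modulus of this expectation is largest, for given marginals, when $Y$ is a multiple of $X$. So it is at most $\|\eta\|\,\|Y\Omega\|=\beta L+O(1)$. Hence $|\beta_*|\le\beta$.
\end{pf}

\subsection{The generator and the coupling constant}
By Lemma \ref{reg}, $P_-$ defines a continuous sesquilinear form on $\D_0$. Commutators with $P_-$ are understood in this sense.

\begin{proposition}\label{generator}
We have $\beta_*>0$, and $P_-=\hh_{\beta_*,\mu}$ on $\D_0$, where
\begin{equation}\label{mu1}
\mu^2=\frac{\pi\beta_*}{\kappa Q\sigma}.
\end{equation}
\end{proposition}
\begin{pf}
By (\ref{ident}) and Proposition \ref{vertex}, as functionals on $\D_0$,
\begin{equation}\label{PJ}
P_-J(f)\Omega=\frac{i\pi}{2\kappa Q\sigma}\,\hat f(P_+)\,(\mathcal E_{\beta_*}-\mathcal E_{-\beta_*}).
\end{equation}
Pairing with $J(f)\Omega$ gives $\mu^2\int_0^\infty|\hat f|^2dp$, with $\mu^2$ as in (\ref{mu1}). This is positive, so $\beta_*>0$.

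For $\Psi\in\D_0$, Lemma \ref{reg} gives $\|(1+P_+)(U(0,s)-1)\Psi\|=o(|s|^{1/2})$. Therefore the matrix elements of $J(f)(0,s)$ on $\D_0$ are differentiable at $s=0$, with derivative $-i[P_-,J(f)]$. Let $f$ and $f_1$ be supported in disjoint intervals. By (\ref{oneside}), $J(f)(0,s)$ commutes with $J(f_1)$ for one of the two signs of $s$. Hence $[[P_-,J(f)],J(f_1)]=0$. By (\ref{hJ}), the same is true for $\hh_{\beta_*,\mu}$.

Let $\mathfrak r=P_--\hh_{\beta_*,\mu}$. Then $\mathfrak r\Omega=0$, and $[\mathfrak r,J(f)]\Omega=0$ by (\ref{hJ}) and (\ref{PJ}). So $[\mathfrak r,J(f)]$ vanishes on the polynomials in $J$ localized to the right of ${\rm supp}f$, applied to $\Omega$. By the Reeh--Schlieder argument it vanishes on $\D_0$. It follows that $\mathfrak r=0$.
\end{pf}

\begin{proposition}\label{coupling}
We have $\kappa=1$, $\beta_*=\beta$ and $\mu^2=\pi B/\sin\pi B$.
\end{proposition}
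\begin{pf}
We compute the two-particle form factor of $T$ in two ways. The field $T$ is even and has dimension $2$. By Lemma \ref{lowest}, $T_2=t\,p_1p_2F(\theta_{12})$ for some constant $t$, and
\[
\langle\theta_1|T(0)|\theta_2\rangle=-t\,p_1p_2F(i\pi+\theta_{12}).
\]
The normalization $\int T(x)dx=P_+$ then gives $t=-1/(2\pi F(i\pi))$.

Next, by (\ref{hT}) and Propositions \ref{vertex} and \ref{generator},
\[
P_-T(f)\Omega=-\frac{\mu^2(2+\beta_*^2)}{8\pi\beta_*^2}\,P_+\hat f(P_+)\,(V^\beta+V^{-\beta})
\]
on $\D_0$. By Lemma \ref{window}~c), both sides are continuous functionals on the domain of $P_-^{1/2}$. Since $\D_0$ is a core, we may evaluate them on two-particle vectors. Formula (\ref{V}) gives $\langle V^{\pm\beta}|\theta_1,\theta_2\rangle=4\sigma^2n_0^2F(\theta_{12})$, and on $\HH_2$ we have $P_-p_1p_2=P_+$. Hence
\[
t=-\frac{\mu^2(2+\beta_*^2)}{4\pi\beta_*^2}\cdot\frac{2\sigma}{\pi F(i\pi)},\qquad\text{that is,}\qquad \mu^2\sigma=\frac{\pi\beta_*^2}{2+\beta_*^2}.
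\]
Comparison with (\ref{mu1}) yields
\[
\beta_*+\frac2{\beta_*}=\kappa\Big(\beta+\frac2\beta\Big).
\]
The function $x+2/x$ is strictly decreasing on $(0,\sqrt2)$, and $0<\beta_*\le\beta$. So the left hand side is at least $\beta+2/\beta$. The right hand side is at most $\beta+2/\beta$, because $\kappa\le1$. Hence both inequalities are equalities, and (\ref{mu1}) gives $\mu^2$.
\end{pf}

We can now state the main result, with the mass restored.

\begin{theorem}\label{thmB}
Let $0<g^2<4\pi$, $\beta=g/\sqrt{4\pi}$ and $\mu>0$, and define $B$ and $m$ by (\ref{S}) and (\ref{mass}).
\begin{description}
\item[a)] The light-front Sinh-Gordon Hamiltonian $\hh_{\beta,\mu}$ in (\ref{h}) is nonnegative and closable on $\D_0$. The selfadjoint operator of its closure is $H=m^2\,WP_-W^*$.
\item[b)] The free wedge algebra $\M_0$, the translations $e^{ixP_+-isH}$ and the vacuum are unitarily equivalent to the corresponding objects of the deformed model with mass $m$ and scattering function (\ref{S}).
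\item[c)] The intersections of translates of $\M_0$ and $\M_0'$ form a local, Poincar\'e covariant net with positive energy, and $\Omega$ is cyclic for every double cone algebra. The theory contains a single scalar particle, of mass $m$, and is asymptotically complete. Its S-matrix is the factorizing one with two-particle scattering function (\ref{S}).
\end{description}
\end{theorem}
\begin{pf}
By Propositions \ref{generator} and \ref{coupling}, and since (\ref{h}) is proportional to $\mu^2$, the form $\hh_{\beta,\mu}$ is the restriction of the form of $m^2WP_-W^*$ to $\D_0$. By Lemma \ref{reg}, $\D_0$ is a form core. This proves a). Part b) follows from a) and Theorem \ref{thmA}, and c) from Theorem \ref{thmA} and fact iii) of Section \ref{deformed}.
\end{pf}

\section{Conclusions and open questions}\label{concl}
For $g^2<4\pi$, deforming a scalar Fermion with the function (\ref{S}) and quantizing the Lagrangian (\ref{Lag}) on a light front lead to the same local quantum field theory. The deformed description supplies what is hard to see from the Hamiltonian: positivity, the spectrum and the scattering states. The Hamiltonian description supplies the local observables, as the Weyl operators of the free current and their translates. The equality $\kappa=1$ also shows that $V'$ belongs to the canonically normalized field. Its one-particle weight, the wave function renormalization constant, is therefore $\pi B(1-B)/(F(i\pi)\sin\pi B)$.

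Theorem \ref{thmA} holds for all $g^2<8\pi$, but we have identified the Hamiltonian only for $g^2<4\pi$. The restriction enters through the inequality $\beta^2/2<1-\beta^2/2$, which allows the exponential fields to be paired with the vectors of $\D_0$. The range $4\pi\le g^2\le8\pi$ would require sharper estimates than Lemma \ref{window}.

We have not shown that the net agrees with one obtained from the Euclidean functional integral. It is also natural to ask whether the method extends to affine Toda theories, whose form factors have similar free field representations.

\end{document}
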